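# The metaplectic–orthogonal equivalence on all Bernstein blocks: Langlands parameters, Arthur packets and unitarity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Li determined the effect on enhanced L-parameters of the equivalence between two Bernstein blocks of the $p$-adic metaplectic group $\mathrm{Mp}(2n)$ and the Iwahori blocks of the two forms of $\mathrm{SO}(2n+1)$. We extend their theorem to all Bernstein blocks, for every $p$ and every additive character. Their root number must be replaced by its monodromy part. We also prove that our equivalence matches Arthur packets and preserves unitarity in both directions. This identifies the genuine unitary dual of $\mathrm{Mp}(2n)$ explicitly with the union of the unitary duals of the two orthogonal groups.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$ with residue cardinality $q$. Fix any nontrivial additive character $\psi$ of $F$. We consider two *towers* of categories.

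* $\mathcal C_n$ is the category of genuine smooth representations of $\mathrm{Mp}(2n)$. As in [CL] we use the eightfold cover. Then $\psi$ identifies each Levi subgroup with a product of general linear groups and a smaller metaplectic group.
* $\mathcal C'_n=\mathrm{Rep}\,\mathrm{SO}(V_n^+)\times\mathrm{Rep}\,\mathrm{SO}(V_n^-)$, where $V_n^\pm$ are the split and non-split quadratic spaces of dimension $2n+1$ and discriminant $1$. The second factor is omitted for $n=0$.

Normalized parabolic induction is written with $\times$ and $\rtimes$.

An L-parameter is a $2n$-dimensional symplectic representation $\phi$ of $WD_F=W_F\times \mathrm{SL}_2(\mathbb C)$. Let $\mathrm{Sy}(\phi)$ be the set of isomorphism classes of its irreducible symplectic constituents. A character of the component group of $\phi$ is a function $\chi:\mathrm{Sy}(\phi)\to\{\pm1\}$. For a symplectic summand $\phi_2$ of $\phi$, put
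$$\chi(\phi_2)=\prod_{\xi\in \mathrm{Sy}(\phi)}\chi(\xi)^{\text{multiplicity of }\xi\text{ in }\phi_2}.$$
The local Langlands correspondence [Ar, Is, GS1] lists the irreducible objects of $\mathcal C_n$ as $\pi_{\phi,\chi}$ and those of $\mathcal C_n'$ as $\sigma_{\phi,\chi}$. The latter is a representation of the split group exactly when $\chi(\phi)=1$.

We use the same notation for Arthur parameters $\Psi$, which are representations of $WD_F\times \mathrm{SL}_2(\mathbb C)$. The components $\pi_{\Psi,\chi}$ and $\sigma_{\Psi,\chi}$ of Arthur packets are recalled in §5. The irreducible $a$-dimensional representation of $\mathrm{SL}_2(\mathbb C)$ is denoted by $S_a$.

### 1.1 Previous results

Gan–Savin [GS2] and Takeda–Wood [TW] constructed equivalences between the two blocks containing the even and odd Weil representations and the Iwahori blocks of $\mathrm{SO}(V_n^\pm)$, for $\psi$ of conductor $4\mathfrak o_F$. The main theorem of Chen–Li [CL] says that these equivalences send
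$$\pi_{\phi,\chi}\longmapsto\sigma_{\phi,\chi\nu_\phi},\qquad \nu_\phi(\xi)=\epsilon(\tfrac12,\xi,\psi).$$

Heiermann and Wu later computed the Hecke algebras of all blocks. They deduced that the categories of finitely generated objects of $\mathcal C_n$ and $\mathcal C'_n$ are equivalent [HW, Theorem 12.10]. Li [Li3] defined Arthur packets for $\mathrm{Mp}(2n)$. J. Chen [ChJ] described the parameters of its supercuspidal representations, constructed its Arthur packets explicitly, and compared them by theta lifting with packets of orthogonal groups of much larger rank.

For blocks that admit suitable types, comparisons of unitarity through Hecke algebras are due to Barbasch–Moy [BM] and Barbasch–Ciubotaru [BC].

### 1.2 The new result

For an irreducible symplectic constituent of an Arthur parameter, put
$$\kappa(\rho\boxtimes S_a\boxtimes S_b)=\begin{cases}-1&\text{if $\rho$ is the trivial character and $a$ is even,}\\ +1&\text{otherwise.}\end{cases}$$
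For L-parameters take $b=1$. Thus $\kappa$ defines a character of every component group.

**Theorem.** *There are equivalences of categories $E:\mathcal C_n\to\mathcal C'_n$, for all $n\ge0$, with the following properties.*

**(a)** *They commute with parabolic induction and Jacquet functors. In particular $E(\tau\rtimes\pi)\cong\tau\rtimes E\pi$, naturally in $\tau$ and $\pi$.*

**(b)** *$E(\pi_{\phi,\chi})\cong\sigma_{\phi,\chi\kappa}$ for every enhanced L-parameter $(\phi,\chi)$.*

**(c)** *$E(\pi_{\Psi,\chi})=\sigma_{\Psi,\chi\kappa}$ for every Arthur parameter $\Psi$ and every $\chi$.*

**(d)** *An irreducible $\pi$ is unitary if and only if $E\pi$ is unitary.*

The existence of an equivalence is due to [HW], although we construct ours directly. To my knowledge, (b) is new outside the two blocks treated in [CL], and (c) and (d) were not known in this generality.

The character $\kappa$ is the ratio of the root number of a constituent to that of its restriction to $W_F$ (Lemma 1). It equals $\nu_\phi$ when $\phi$ is trivial on inertia. So on the two blocks of [CL], formula (b) is the formula of Chen–Li. Neither $\nu_\phi$ nor the trivial character can replace $\kappa$ in general.

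* Let $\xi$ be a quadratic character with $\xi(-1)=-1$, and let $\phi=\xi\boxtimes S_2$. Then $\nu_\phi=-1$. By Proposition 2, $\pi_{\phi,1}$ is not supercuspidal, so it is not projective. But $\sigma_{\phi,-1}$ is a representation of a compact group, so it is projective. No equivalence can match them.
* The bijection $\pi_{\phi,\chi}\mapsto\sigma_{\phi,\chi}$, which is the theta correspondence, does not preserve unitarity. It sends the odd Weil representation of $\mathrm{Mp}(4)$ to the Langlands quotient of $|\cdot|^{3/2}\rtimes \mathrm{St}_{\mathrm{SO}(3)}$, which is not unitary [Ca].

By (c) and (d), unitarity results for orthogonal groups transfer to $\mathrm{Mp}(2n)$. For example, suppose $E\pi$ is a representation of the split group that is of good parity [AM] or of purely bad parity [Lo]. Those papers show that $E\pi$ is unitary exactly when it lies in an Arthur packet. The same therefore holds for $\pi$.

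In §3 we reduce (b) to supercuspidal representations and representations of corank one. In §4 we construct $E$ and prove (a) and (b). Parts (c) and (d) are proved in §5 and §6. No types are used.

## 2. Quoted results

Like [CL], we rely on the endoscopic classification [Ar, Is]. We use the general theory of $p$-adic groups freely: Bernstein's decomposition and projective generators, the geometric lemma, Casselman's criterion, the Langlands classification, and standard intertwining operators [Wa]. For covering groups see [BJ], [Li1] and [HW, §§1–2].

The letter $\rho$ denotes a unitary supercuspidal representation of some $\mathrm{GL}_d(F)$, identified with its parameter. We write $\tau_\varphi$ for the standard module of a general linear group with parameter $\varphi$, and $\omega_\tau$ for a central character. The essentially square-integrable representation with segment $\rho|\cdot|^y,\dots,\rho|\cdot|^x$ is $\delta[y,x]$. Put $\delta_a=\tau_{\rho\boxtimes S_a}$ and $\delta_0=1$.

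For real $x$, let $D_{\rho,x}\pi$ be the coefficient of $\rho|\cdot|^x$ in the semisimplified Jacquet module of $\pi$, for the maximal Levi subgroup with factor $\mathrm{GL}_d$. In both towers, $D=D_{\rho,x}$ satisfies the Leibniz rule [Ta, HM]
$$D(\delta\rtimes\pi)=\partial\delta\rtimes\pi+\delta\rtimes D\pi \tag{1}$$
for essentially square-integrable $\delta$. Here $\partial\delta$ has at most two terms. The first removes the top of the segment if it is $\rho|\cdot|^x$. The second removes the bottom if it is $\rho^\vee|\cdot|^{-x}$.

**The Langlands correspondence** [Ar, Is, GS1]. The following hold for the $\pi_{\phi,\chi}$ and equally for the $\sigma_{\phi,\chi}$.

**(L1)** $\pi_{\phi,\chi}$ is tempered if and only if $\phi$ is bounded. It is square-integrable if and only if $\phi$ is *discrete*, that is, a multiplicity-free sum of irreducible symplectic representations.

**(L2)** If $\phi=\varphi\oplus\phi_0\oplus\varphi^\vee$ is bounded, then $\tau_\varphi\rtimes\pi_{\phi_0,\chi_0}=\bigoplus_\chi\pi_{\phi,\chi}$, summed over the extensions $\chi$ of $\chi_0$.

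**(L3)** Suppose $\phi=\varphi\oplus\phi_0\oplus\varphi^\vee$, where $\phi_0$ is bounded and all constituents of $\varphi$ have positive exponent. Then $\pi_{\phi,\chi}$ is the unique irreducible quotient of $\tau_\varphi\rtimes\pi_{\phi_0,\chi}$.

**Endoscopy.** For bounded $\phi$, let $\Theta_\phi=\sum_{\chi(\phi)=1}\sigma_{\phi,\chi}$ be the stable character of the split group. In the situation of (L3), put $\Theta_\phi=\tau_\varphi\rtimes\Theta_{\phi_0}$.

Let $\Theta_1,\Theta_2$ be stable virtual characters of split odd orthogonal groups of total rank $n$. Write $\mathcal T(\Theta_1,\Theta_2)$ for their transfer to $\mathrm{Mp}(2n)$. Write $\mathcal T'(\Theta_1,\Theta_2)$ for the sum of their transfers to the two pure inner forms $\mathrm{SO}(V_n^\pm)$, each multiplied by its Kottwitz sign. Put $\epsilon(\phi)=\epsilon(\frac12,\phi,\psi)$.

**(T1)** [Lu; Ar, Is] For bounded $\phi=\phi_1\oplus\phi_2$ with both summands symplectic,
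$$\epsilon(\phi_2)\,\mathcal T(\Theta_{\phi_1},\Theta_{\phi_2})=\sum_\chi\chi(\phi_2)\pi_{\phi,\chi},\qquad \mathcal T'(\Theta_{\phi_1},\Theta_{\phi_2})=\sum_\chi\chi(\phi_2)\sigma_{\phi,\chi}.$$

**(T2)** [Li2, Theorem 3.4.6]
$$\mathcal T(\tau_1\rtimes\Theta_1,\tau_2\rtimes\Theta_2)=\omega_{\tau_2}(-1)\,\tau_1\times\tau_2\rtimes\mathcal T(\Theta_1,\Theta_2).$$
By the usual parabolic descent, the same holds for $\mathcal T'$ without the sign.

**(T3)** [ChF, Theorem 3.1] For $D=D_{\rho,x}$,
$$D\,\mathcal T(\Theta_1,\Theta_2)=\mathcal T(D\Theta_1,\Theta_2)+\omega_\rho(-1)\,\mathcal T(\Theta_1,D\Theta_2).$$
The same holds for $\mathcal T'$ without the sign [Hi, §5].

**(T4)** [Mo; Xu, §7] Let $\phi$ be discrete and $x>0$. Then $D_{\rho,x}\Theta_\phi=0$ unless $\phi$ contains $\rho\boxtimes S_{2x+1}$. In that case $D_{\rho,x}\Theta_\phi=\Theta_{\phi^-}$, where $\phi^-$ is obtained by replacing this constituent by $\rho\boxtimes S_{2x-1}$.

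**(T5)** [Ar, §2.2] The stable character $\Theta_\Psi$ of an Arthur parameter is a linear combination of the $\Theta_\phi$ with $\lambda_\phi=\lambda_\Psi$. Here $\lambda_\phi$ and $\lambda_\Psi$ are the representations of $W_F$ obtained by inserting $\mathrm{diag}(|w|^{1/2},|w|^{-1/2})$ in each $\mathrm{SL}_2$.

**Rank one.** The next statement is due to Harish-Chandra and Silberger [Si; He, §1]. For the metaplectic group see [HW, §2] or [GS1, §10].

**(R)** Let $\pi_0$ be supercuspidal, in either tower. Let $\ell$ be the number of unramified characters fixing $\rho$, and put $X=q^{-\ell z}$. Consider the standard intertwining operator and the $\mu$-function of $\rho|\cdot|^z\rtimes\pi_0$.

* If no unramified twist of $\rho$ is self-dual, the operator has no poles and $\mu$ is a positive constant.
* Suppose $\rho$ is self-dual, and let $\rho_\pm$ be its twists at $X=\pm1$. The operator has no poles outside $X=\pm1$. There is a unique $\alpha_\pm\ge0$ such that $\rho_\pm|\cdot|^{\alpha_\pm}\rtimes\pi_0$ is reducible. Up to a positive constant,
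$$\mu^{-1}=c(X)c(X^{-1}),\qquad c(X)=\frac{(1-q^{-\ell\alpha_+}X)(1+q^{-\ell\alpha_-}X)}{(1-X)(1+X)}. \tag{2}$$

## 3. Jacquet modules and rigidity

For symplectic $\phi$, let $\epsilon_0(\phi)$ be the root number of the restriction of $\phi$ to $W_F\times\{1\}$.

**Lemma 1.** *We have $\epsilon(\phi)=\kappa(\phi)\epsilon_0(\phi)$ and $\epsilon_0(\phi)=\epsilon(\lambda_\phi)$. Likewise $\epsilon_0(\Psi|_{WD_F})=\epsilon(\lambda_\Psi)$.*

*Proof.* For $\phi=\varphi\oplus\varphi^\vee$, both root numbers equal $\det\varphi(-1)$, and $\kappa(\phi)=1$. For irreducible symplectic $\phi=\rho\boxtimes S_a$, we have [GR, §2.2]
$$\epsilon(\phi)=\epsilon(\rho)^a\det(-\mathrm{Frob}\mid\rho^{I_F})^{a-1}.$$
The determinant is $1$ unless $\rho$ is an unramified character. In that case $\rho^2=1$ and $a$ is even, so the last factor is $-\rho(\mathrm{Frob})$. This proves the first identity. The others follow from $\epsilon(\rho|\cdot|^x)\epsilon(\rho|\cdot|^{-x})=\epsilon(\rho)^2$. ∎

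We relabel the irreducible representations by
$$[\phi,\chi]=\pi_{\phi,\chi\kappa},\qquad[\phi,\chi]'=\sigma_{\phi,\chi}.$$
Properties (L1)–(L3) still hold, since $\kappa$ is defined constituent by constituent. Part (b) of the Theorem says that $E[\phi,\chi]\cong[\phi,\chi]'$. By Lemma 1, the first identity in (T1) becomes
$$\epsilon_0(\phi_2)\,\mathcal T(\Theta_{\phi_1},\Theta_{\phi_2})=\sum_\chi\chi(\phi_2)[\phi,\chi]. \tag{3}$$

Let $\phi$ be a sum of irreducible symplectic representations. Fix $\rho$ and $x>0$, and put $a=2x+1$ and $D=D_{\rho,x}$. Let $m$ be the multiplicity of $\rho\boxtimes S_a$ in $\phi$, taken to be $0$ if $a\notin\mathbb Z$. Form $\phi^-$ by replacing all $m$ copies by $\rho\boxtimes S_{a-2}$.

A character $\eta$ for $\phi^-$ defines a character $\eta^+$ for $\phi$. Its value on $\rho\boxtimes S_a$ is $\eta(\rho\boxtimes S_{a-2})$, read as $1$ if $a=2$. Elsewhere it agrees with $\eta$. The map $\eta\mapsto\eta^+$ is injective.

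**Proposition 2.** *We have $D^{m+1}[\phi,\chi]=0$, and*
$$D^m[\phi,\chi]=\begin{cases}m!\,[\phi^-,\eta]&\text{if }\chi=\eta^+,\\0&\text{if $\chi$ is not of this form.}\end{cases}$$
*The same formulas hold for $[\phi,\chi]'$.*

This kind of computation is due to Mœglin; see [Xu, At], and [CL, ChJ] for metaplectic discrete series. What we need is that the formulas in the two towers are identical.

*Proof.* We first show that
$$D^{m+1}\Theta_\phi=0,\qquad D^m\Theta_\phi=m!\,\Theta_{\phi^-}. \tag{4}$$
Write $\phi=\phi_0\oplus2\varphi$ with $\phi_0$ discrete. Then $\Theta_\phi=\tau_\varphi\rtimes\Theta_{\phi_0}$ by (L2). The operator $\partial$ kills each square-integrable factor of $\tau_\varphi$ other than $\delta_a$. Moreover $\partial^2\delta_a=2\delta_{a-2}$ and $\partial^3\delta_a=0$. The case $m=0$ of (4) now follows from (1) and (T4). Applying this case to $\phi_0^-$ gives $D^2\Theta_{\phi_0}=0$. The general case then follows from (1) and (T4).

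Now write $\phi=\phi_1\oplus\phi_2$, with $m=m_1+m_2$ accordingly. By (T3) and (4),
$$D^m\mathcal T(\Theta_{\phi_1},\Theta_{\phi_2})=m!\,\omega_\rho(-1)^{m_2}\,\mathcal T(\Theta_{\phi_1^-},\Theta_{\phi_2^-}),$$
and $D^{m+1}$ gives zero. If $m_2>0$ then $\rho$ is self-dual, so
$$\epsilon_0(\phi_2)/\epsilon_0(\phi_2^-)=\epsilon(\rho)^{2m_2}=\omega_\rho(-1)^{m_2}.$$
Applying $D^m$ to (3) therefore gives
$$\sum_\chi\chi(\phi_2)\,D^m[\phi,\chi]=m!\sum_\eta\eta^+(\phi_2)\,[\phi^-,\eta].$$
The functions $\phi_2\mapsto\chi(\phi_2)$ are linearly independent, and the result follows. In the orthogonal tower the proof is the same, without the signs. ∎

**Corollary 3.**

1. *$\pi_0=[\phi_0,\chi_0]$ is supercuspidal if and only if $\pi_0'=[\phi_0,\chi_0]'$ is.*
2. *In that case $\pi_0$ and $\pi_0'$ have the same numbers $\alpha_\pm$ for every self-dual $\rho$, and these lie in $\frac12\mathbb Z$.*
3. *The real exponents in the supercuspidal support of a tempered representation lie in $\frac12\mathbb Z$.*

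*Proof.* By Casselman's criterion, a square-integrable representation is supercuspidal exactly when it is killed by every $D_{\rho,x}$ with $x>0$. This gives (1).

For $x>0$, the representation $\rho|\cdot|^x\rtimes\pi_0$ is reducible exactly when there is a square-integrable $\pi$ with $D_{\rho,x}\pi=\pi_0$. This gives (2).

For (3), use (L2) to reduce to a square-integrable $\pi$. If $\pi$ is not supercuspidal, it embeds in $\rho|\cdot|^x\rtimes D_{\rho,x}\pi$ for some $x\in\frac12\mathbb Z_{>0}$, with $D_{\rho,x}\pi$ irreducible and tempered. Induct on the rank. ∎

**Proposition 4 (rigidity).** *Let $E$ be a family of equivalences satisfying (a). Suppose (b) holds for every supercuspidal $\pi_0$, and for the summands of every reducible $\rho\rtimes\pi_0$ with $\rho$ unitary supercuspidal. Then (b) holds for all irreducible representations.*

*Proof.* By (a), $E$ commutes with each $D_{\rho,x}$. By Casselman's criterion it preserves square-integrability. We induct on $n$. Let $\pi=[\phi,\chi]$.

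*Step 1: $\phi$ is discrete.* We may assume $\pi$ is not supercuspidal. Choose $D=D_{\rho,x}$ with $x>0$ and $D\pi\ne0$. Then $D\pi=[\phi^-,\eta]$ with $\chi=\eta^+$. By induction, the square-integrable representation $E\pi$ satisfies $DE\pi=[\phi^-,\eta]'$. By Proposition 2, the only square-integrable representation with this property is $[\phi,\eta^+]'$.

*Step 2: $\phi=\phi_0\oplus2\xi$, where $\phi_0$ is discrete and $\xi=\rho\boxtimes S_a$ is symplectic and does not occur in $\phi_0$.* By (L2),
$$\tau_\xi\rtimes[\phi_0,\chi_0]=[\phi,\chi_+]\oplus[\phi,\chi_-],\qquad\chi_\pm(\xi)=\pm1.$$
By (a) and induction, $E$ sends these two summands to the $[\phi,\chi_\pm]'$ in some order. If $a=1$ and $[\phi_0,\chi_0]$ is supercuspidal, the order is right by hypothesis.

Otherwise choose $D$ as follows. If $a\ge2$, take $D=D_{\rho,(a-1)/2}$, so that $m=2$. If $a=1$, take any $D$ with positive exponent that does not kill $[\phi_0,\chi_0]$, so that $m=1$. By (1), $D^m$ does not kill the induced representation. A nonzero value of $D^m[\phi,\chi]'$ determines $\chi$, so
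$$D^m[\phi,\chi_+]'\ne D^m[\phi,\chi_-]'.$$
Induction and Proposition 2 give $D^mE[\phi,\chi_+]=D^m[\phi,\chi_+]'$. Hence the order is right.

*Step 3: $\phi$ is bounded.* Write $\phi=\varphi\oplus\phi_0\oplus\varphi^\vee$ with $\phi_0$ discrete. By (L2), (a) and Step 1, $E\pi=[\phi,\tilde\chi]'$ with $\tilde\chi=\chi$ on $\mathrm{Sy}(\phi_0)$. For $\xi\in\mathrm{Sy}(\phi)\setminus\mathrm{Sy}(\phi_0)$, repeat the argument with $\phi_0\oplus2\xi$ in place of $\phi_0$, using Step 2. This gives $\tilde\chi(\xi)=\chi(\xi)$.

The general case follows from (L3) and (a). ∎

## 4. Construction of the equivalence

We follow the method of Bernstein and Heiermann [He, HW]. We give the details because we must control the signs of the generators and the Hermitian forms.

### 4.1 Projective generators

Choose a set $\mathcal R$ of unitary representatives for the inertial classes of supercuspidal representations of all $\mathrm{GL}_d(F)$, closed under contragredients. For $\rho\in\mathcal R$, with $\ell$ as in (R), write
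$$\rho=\mathrm{Ind}_H^{\mathrm{GL}_d}\rho^\natural,\qquad H=\{g:\ \ell\mid\mathrm{val}\det g\}.$$
Put $\underline\rho=\mathrm{Ind}_H^{\mathrm{GL}_d}(\rho^\natural\otimes\mathbb C[X^{\pm1}])$, where $g\in H$ acts on the second factor by $X^{\mathrm{val}(\det g)/\ell}$. This is Bernstein's projective generator of the block of $\rho$. Its endomorphism ring is $\mathbb C[X^{\pm1}]$, and its fibre at $X=q^{-\ell z}$ is $\rho|\cdot|^z$. The inner product on $\rho^\natural$ gives it an invariant Hermitian form with values in $\mathbb C[X^{\pm1}]$, where $\bar X=X^{-1}$.

Fix a supercuspidal $\pi_0$ in either tower, attached to a symplectic or quadratic space $V_0$. For a word $\mathbf r=(\rho_1,\dots,\rho_k)$ in $\mathcal R$, put
$$\Sigma_{\mathbf r}=\underline\rho_1\boxtimes\dots\boxtimes\underline\rho_k\boxtimes\pi_0,\qquad \Pi_{\mathbf r}=\underline\rho_1\times\dots\times\underline\rho_k\rtimes\pi_0.$$
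Here $\Pi_{\mathbf r}$ is induced from a standard parabolic subgroup $P_{\mathbf r}$ of the group $G$ attached to $Y\oplus V_0\oplus Y^*$, where $Y=F^{d_1}\oplus\dots\oplus F^{d_k}$. It is a module over $\mathcal A=\mathbb C[X_1^{\pm1},\dots,X_k^{\pm1}]$. Let $\mathcal K$ be the fraction field of $\mathcal A$.

The group $W$ of signed permutations of $k$ letters acts on words and on $\mathcal A$. Its simple reflections are the adjacent transpositions $s_1,\dots,s_{k-1}$ and the sign change $s_k$. The last one replaces $\rho_k$ by $\rho_k^\vee$ and $X_k$ by $X_k^{-1}$. The Bernstein blocks correspond to pairs $(\Omega,\pi_0)$, where $\Omega$ is a $W$-orbit of words. The representation
$$\Pi=\bigoplus_{\mathbf r\in\Omega}\Pi_{\mathbf r}$$
is a finitely generated projective generator of the block. Put $\mathcal H=\mathrm{End}_G(\Pi)$, and let $1_{\mathbf r}\in\mathcal H$ be the projection onto $\Pi_{\mathbf r}$.

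Fix a Haar measure on $F$ and a basis of $V_0$. Standard coordinates then give Haar measures on the root subgroups of the diagonal torus of $\mathrm{GL}(Y)$ in $G$. These are invariant under signed permutation matrices. We use the product measures on unipotent groups, and we integrate over $P\backslash G$ by integrating over the opposite unipotent radical.

This gives $\Pi$ a $G$-invariant $\mathcal A$-valued Hermitian form $\langle\ ,\ \rangle$, compatible with induction in stages, for which the $\Pi_{\mathbf r}$ are orthogonal. Compact subgroups act trivially on the polynomial factors. So, by Mackey's formula, each $\Pi^K$ with $K$ compact open has a finite orthonormal $\mathcal A$-basis.

### 4.2 Rank one

Take $k=1$ and $s=s_1$. In the orthogonal case let $\dot w$ exchange the standard bases of $Y$ and $Y^*$ and act by $(-1)^d$ on $V_0$. In the metaplectic case let $\dot w$ be a fixed lift of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\in\mathrm{Sp}(Y\oplus Y^*)$. In both cases $\dot w$ acts on the Levi subgroup by $(g,h)\mapsto({}^tg^{-1},h)$. For the metaplectic group this can be read off from the Schrödinger model.

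Choose an isomorphism $A_\rho$ from the twist of $\underline\rho$ by $g\mapsto{}^tg^{-1}$ onto $\underline{\rho^\vee}$. It is $s$-semilinear and unique up to $\mathcal A^\times$. Define $J_\rho:\mathcal K\otimes\Pi_\rho\to\mathcal K\otimes\Pi_{\rho^\vee}$ by rational continuation of
$$(J_\rho f)(g)=A_\rho\int_U f(\dot w^{-1}ug)\,du,$$
where $U$ is the unipotent radical of $P_\rho$. The composition and adjunction formulas for intertwining operators give
$$J_{\rho^\vee}J_\rho\in\mathcal A^\times\mu^{-1},\qquad\langle J_\rho u,J_\rho v\rangle=C\cdot s\big(\mu^{-1}\langle u,v\rangle\big)\quad(C>0). \tag{5}$$

**Suppose $\rho\ne\rho^\vee$.** By (R) and (5), we can choose $A_\rho$ and $A_{\rho^\vee}$ so that $J_\rho:\Pi_\rho\to\Pi_{\rho^\vee}$ and $J_{\rho^\vee}$ are mutually inverse semilinear isometries. Put $T_\rho=J_\rho$.

**Suppose $\rho=\rho^\vee$.** Put $R=c^{-1}J_\rho$, with $c$ as in (2). Scale $A_\rho$ so that $\langle Ru,Rv\rangle=s\langle u,v\rangle$. By (5), $R^2\in\mathcal A^\times$. Since $R^2$ commutes with $R$, it is $s$-invariant, hence a constant of modulus one. Scale again so that $R^2=1$.

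In an orthonormal basis of $\Pi_\rho^K$, the matrix of $R$ is rational and unitary on $|X|=1$. It is therefore regular there. So $R$ induces involutions $R_\pm$ of the fibres $\rho_\pm\rtimes\pi_0$ at $X=\pm1$.

We single out a *distinguished summand* of each of these fibres. If the fibre is irreducible, take the whole fibre. Otherwise (L2) shows that it has two inequivalent summands, and we take the one with $\chi(\rho_\pm)=+1$. Multiplying $A_\rho$ by one of $\pm1,\pm X$ preserves the previous normalizations. We use this freedom to make both $R_+$ and $R_-$ the identity on the distinguished summands. Put
$$T_\rho=J_\rho-c=c\,(R-1).$$

This operator preserves $\Pi_\rho$. Indeed, $J_\rho$ and $c$ are regular outside $X=\pm1$. If $\alpha_\pm=0$, then $c$ is also regular at $\pm1$. If $\alpha_\pm>0$, then $c$ has a simple pole there, but the fibre is irreducible and $R_\pm=1$.

With these choices,
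$$J_\rho^2=c(X)c(X^{-1}),\qquad\langle J_\rho u,J_\rho v\rangle=s\big(c(X)c(X^{-1})\langle u,v\rangle\big).$$

**General linear groups.** Let $J_{\rho_1,\rho_2}$ be the standard operator from $\underline\rho_1\times\underline\rho_2$ to $\mathcal K\otimes(\underline\rho_2\times\underline\rho_1)$, formed with the block permutation matrix and the exchange of tensor factors. There is $b\in\mathcal K$, zero if $\rho_1\neq\rho_2$, such that
$$T_{\rho_1,\rho_2}=J_{\rho_1,\rho_2}-b$$
maps $\underline\rho_1\times\underline\rho_2$ into $\underline\rho_2\times\underline\rho_1$.

To see this, note that the Bruhat filtration of the Jacquet module splits, because its graded pieces are projective. So integration over the open cell extends to the whole Jacquet module, and Frobenius reciprocity gives $T_{\rho_1,\rho_2}$. The difference $J_{\rho_1,\rho_2}-T_{\rho_1,\rho_2}$ comes from the closed cell, so it is a scalar $b$ as stated. We use the same $b$ in both towers.

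### 4.3 The endomorphism algebra

For general $k$, induce the operators of §4.2. This gives operators $J_1,\dots,J_k$ on $\mathcal K\otimes\Pi$ and elements $T_1,\dots,T_k$ of $\mathcal H$. They satisfy
$$J_i\,a=s_i(a)J_i\quad(a\in\mathcal K),\qquad J_i1_{\mathbf r}=1_{s_i\mathbf r}J_i,$$
$$J_i^21_{\mathbf r}=\gamma_{i,\mathbf r}1_{\mathbf r},\qquad T_i1_{\mathbf r}=(J_i-b_{i,\mathbf r})1_{\mathbf r}, \tag{6}$$
$$\langle J_iu,J_iv\rangle=s_i\big(j_{i,\mathbf r}\langle u,v\rangle\big)\qquad(u,v\in\mathcal K\otimes\Pi_{\mathbf r}). \tag{7}$$
Here $\gamma_{i,\mathbf r},j_{i,\mathbf r}\in\mathcal K^\times$ and $b_{i,\mathbf r}\in\mathcal K$, with $b_{i,\mathbf r}=0$ unless $s_i\mathbf r=\mathbf r$. These coefficients depend on $\pi_0$ and on the tower only through the numbers $\alpha_\pm$.

**Proposition 5.** *The $J_i$ satisfy the braid relations, and so define operators $J_w$ for $w\in W$. The $J_w1_{\mathbf r}$ form a $\mathcal K$-basis of the algebra $\mathcal B$ generated by $\mathcal K$, the $1_{\mathbf r}$ and the $J_i$. The algebra $\mathcal H$ is the subalgebra of $\mathcal B$ generated by $\mathcal A$, the $1_{\mathbf r}$ and the $T_i$.*

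*Proof.* By the product formula for intertwining operators, the composite along a reduced word for $w$ is given on $\Pi_{\mathbf r}$ by
$$(J_wf)(g)=A_w\int_{U_w}f(\dot w^{-1}ug)\,du. \tag{8}$$
Here $\dot w$ is the product of the representatives. The bijection $A_w:\Sigma_{\mathbf r}\to\Sigma_{w\mathbf r}$ is composed of exchanges of factors and maps $A_\rho$. The group $U_w$ parametrizes the Bruhat cell $C_w=P_{\mathbf r}\backslash P_{\mathbf r}\dot w^{-1}P_{w\mathbf r}$.

We must check that $\dot w$ and $A_w$ agree on the two sides of each braid relation. Only the relation $s_{k-1}s_ks_{k-1}s_k=s_ks_{k-1}s_ks_{k-1}$ needs comment. On both sides, $A_w$ applies $A_{\rho_{k-1}}$ and $A_{\rho_k}$ once each, to the corresponding factors. The two elements $\dot w$ are the products, in the two orders, of the rank-one representatives for the last two blocks of $Y$. These representatives commute. This is clear in the orthogonal case. In the metaplectic case, the preimages of the symplectic groups of two orthogonal subspaces commute.

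By the geometric lemma, the $\mathcal K$-dimension of $\mathrm{Hom}_G(\Pi_{\mathbf r},\mathcal K\otimes\Pi_{\mathbf s})$ is at most the number of $w$ with $w\mathbf r=\mathbf s$. The corresponding $J_w$ are linearly independent, because they are semilinear for distinct automorphisms of $\mathcal A$. So they form a basis. Together with (6), this proves the assertion about $\mathcal B$. It also shows that $\mathcal H=\{h\in\mathcal B:h\Pi\subset\Pi\}$.

Let $T_w$ be the product of the $T_i$ along some reduced word for $w$. By (6),
$$T_w1_{\mathbf r}\in J_w1_{\mathbf r}+\sum_{v\mathbf r=w\mathbf r,\ \dim C_v<\dim C_w}\mathcal K\,J_v1_{\mathbf r}. \tag{9}$$
Indeed, the other terms arise by omitting reflections that fix the word on which they act. Dimensions of cells are subadditive along products, and additive along reduced ones.

Now let $h=\sum a_vJ_v1_{\mathbf r}$ map $\Pi_{\mathbf r}$ into $\Pi_{\mathbf s}$. Among the $w$ with $a_w\ne0$, choose one with $\dim C_w$ maximal. The point $P_{\mathbf r}\dot w^{-1}$ lies in the closure of no other $C_v$ with $a_v\neq0$. For $f$ supported near this point, (8) gives
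$$(hf)(1)=a_w(J_wf)(1).$$
The vector $(J_wf)(1)$ can be any element of $\Sigma_{\mathbf s}$. Since $\Sigma_{\mathbf s}$ is free over $\mathcal A$, it follows that $a_w\in\mathcal A$. Subtract $a_wT_w1_{\mathbf r}$ and repeat. By (9) the process terminates. ∎

### 4.4 Proof of (a) and (b)

By Corollary 3, the map $(\Omega,\pi_0)\mapsto(\Omega,\pi_0')$ is a bijection between the blocks of $\mathcal C_n$ and those of $\mathcal C'_n$. We put primes on all objects attached to the orthogonal block. By the same corollary, corresponding blocks have the same coefficients in (6) and (7).

Proposition 5 therefore gives an isomorphism $\mathcal B\cong\mathcal B'$ that fixes $\mathcal K$ and the $1_{\mathbf r}$ and sends $J_i$ to $J'_i$. It restricts to an isomorphism $\mathcal H\cong\mathcal H'$. We identify these algebras and define $E$ on the block by
$$E(N\otimes_{\mathcal H}\Pi)=N\otimes_{\mathcal H}\Pi'\qquad(N\text{ a right $\mathcal H$-module}).$$

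A block of $\mathrm{GL}_d$ has a projective generator $\Gamma=\bigoplus\underline\rho_1\times\dots\times\underline\rho_l$, summed over the rearrangements of a word. The proof of Proposition 5 gives the analogous generators for $\mathrm{End}\,\Gamma$. The representation $\Gamma\boxtimes\Pi$ is a projective generator of a block of the maximal Levi subgroup $M=\mathrm{GL}_d\times G$, with endomorphism algebra $\mathcal H_M=\mathrm{End}\,\Gamma\otimes\mathcal H$.

The representation $\Gamma\rtimes\Pi$ is a sum of some of the $\Pi_{\mathbf r}$ for the larger group. On it the generators of $\mathcal H_M$ act by the corresponding generators for the larger group, in the same way in both towers. Hence
$$E\big(N\otimes_{\mathcal H_M}(\Gamma\rtimes\Pi)\big)=N\otimes_{\mathcal H_M}(\Gamma\rtimes\Pi'), \tag{10}$$
naturally in $N$. So $E$ commutes with induction. By adjunction it commutes with Jacquet functors. This proves (a).

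For (b) we check the hypotheses of Proposition 4. Taking $k=0$ gives $E\pi_0=\pi_0'$. Now take $k=1$, and suppose that $\rho_\pm\rtimes\pi_0=\Pi_\rho/(X\mp1)\Pi_\rho$ is reducible. Then $c$ is regular and nonzero at $\pm1$, and $T_\rho$ induces $c(\pm1)(R_\pm-1)$ on this fibre.

Every endomorphism of the fibre lifts to the projective object $\Pi_\rho$, and $\mathcal H=\mathcal A+\mathcal AT_\rho$. So $R_\pm$ is not scalar. The kernel of $T_\rho$ on the fibre is therefore exactly the distinguished summand. The same holds in the orthogonal tower. Thus $E$ matches the distinguished summands, and hence also the other two summands. Proposition 4 gives (b). ∎

## 5. Arthur packets

Let $\Psi_{\mathrm{ev}}$ be the sum of the constituents $\rho\boxtimes S_a\boxtimes S_b$ of $\Psi$ with $b$ even. The virtual representations $\pi_{\Psi,\chi}$ and $\sigma_{\Psi,\chi}$ are characterized by the following identities, for all decompositions $\Psi=\Psi_1\oplus\Psi_2$ into symplectic summands:
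$$\epsilon(\Psi_2|_{WD_F})\,\mathcal T(\Theta_{\Psi_1},\Theta_{\Psi_2})=\sum_\chi\chi(\Psi_{\mathrm{ev}})\chi(\Psi_2)\,\pi_{\Psi,\chi}, \tag{11}$$
$$\mathcal T'(\Theta_{\Psi_1},\Theta_{\Psi_2})=\sum_\chi\chi(\Psi_{\mathrm{ev}})\chi(\Psi_2)\,\sigma_{\Psi,\chi}. \tag{12}$$
The first is Li's definition [Li3]. The second is Arthur's on the split group, and we take it as the definition on the non-split group.

*Proof of (c).* For bounded $\phi_1,\phi_2$, part (b), formula (3) and (T1) give
$$E\,\mathcal T(\Theta_{\phi_1},\Theta_{\phi_2})=\epsilon_0(\phi_2)\,\mathcal T'(\Theta_{\phi_1},\Theta_{\phi_2}).$$
This extends to all L-parameters by (a) and (T2), because
$$\epsilon_0(\varphi\oplus\phi_0\oplus\varphi^\vee)=\omega_{\tau_\varphi}(-1)\,\epsilon_0(\phi_0).$$

Expand $\Theta_{\Psi_1}$ and $\Theta_{\Psi_2}$ by (T5). By Lemma 1, every $\phi_2$ that occurs satisfies
$$\epsilon_0(\phi_2)=\epsilon(\lambda_{\Psi_2})=\kappa(\Psi_2|_{WD_F})\,\epsilon(\Psi_2|_{WD_F}).$$
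From the definition of $\kappa$ we have $\kappa(\Psi_2|_{WD_F})=\kappa(\Psi_2)$. So $E$ sends the left side of (11) to $\kappa(\Psi_2)$ times the left side of (12).

Finally $\kappa(\Psi_{\mathrm{ev}})=1$, because a symplectic $\mathbf 1\boxtimes S_a\boxtimes S_b$ with $b$ even has $a$ odd. Comparing coefficients proves (c). ∎

## 6. Unitarity

We first join the Hecke algebras of two corresponding blocks into one $*$-algebra. We then apply Vogan's deformation argument for signatures [Vo], in the spirit of [BM]. Two further steps are needed. Proposition 9 fixes a sign for each tempered representation. Lemma 11 replaces the use of types and of independence of $K$-characters in [BM].

### 6.1 A $*$-algebra linking the two groups

Fix corresponding blocks of $G$ and $G'$. Give $\mathbf\Pi=\Pi\oplus\Pi'$ the orthogonal sum of the $\mathcal A$-valued forms. For compact open subgroups $K\subset G$ and $K'\subset G'$, let $e_K$ and $e_{K'}$ be the averaging projections of $\mathbf\Pi$ onto $\Pi^K$ and $\Pi'^{K'}$. Define
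$$\mathcal L=\{f\in\mathrm{End}_{\mathcal H}(\mathbf\Pi):\ f=(e_K+e_{K'})f(e_K+e_{K'})\text{ for some }K,K'\}.$$

Let $Q_K$ be the component of $\mathrm{ind}_K^G\mathbf 1$ in the block. It is finitely generated and projective, and it is a generator when $K$ is small. Since $\Pi^K=\mathrm{Hom}_G(Q_K,\Pi)$, Morita theory gives the following facts, and their analogues for $G'$.

* $e_K\mathcal Le_K$ is the component of the Hecke algebra of $(G,K)$ in the block.
* $\mathcal Le_K\mathcal L=\mathcal L$ for small $K$.
* The functor
$$V=N\otimes_{\mathcal H}\Pi\ \longmapsto\ \mathbf V=N\otimes_{\mathcal H}\mathbf\Pi=V\oplus EV$$
is an equivalence from the block to the category of nondegenerate $\mathcal L$-modules.

We use boldface for the $\mathcal L$-module attached to a representation of either group.

**Lemma 6.** *$\mathcal L$ is stable under taking adjoints for $\langle\ ,\ \rangle$. On the Hecke algebras of $G$ and $G'$, this involution is the usual one, $f^*(g)=\overline{f(g^{-1})}$.*

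*Proof.* Each $f\in\mathcal L$ has an $\mathcal A$-linear adjoint $f^*$, since $\Pi^K\oplus\Pi'^{K'}$ has an orthonormal basis. It commutes with the self-adjoint projections $1_{\mathbf r}$. Extend scalars to $\mathcal K$. Then $f$ commutes with each $J_i$. Formula (7) holds on all of $\mathcal K\otimes1_{\mathbf r}\mathbf\Pi$, because its coefficient is the same in both towers. For $u,v$ in this space,
$$\langle J_iu,f^*J_iv\rangle=\langle J_ifu,J_iv\rangle=s_i\big(j_{i,\mathbf r}\langle u,f^*v\rangle\big)=\langle J_iu,J_if^*v\rangle.$$
So $f^*$ commutes with $J_i$, and hence with $\mathcal H$. The last assertion follows from the invariance of the forms under $G$ and $G'$. ∎

A form $h$ on an $\mathcal L$-module is *invariant* if $h(fu,v)=h(u,f^*v)$ for all $f\in\mathcal L$. Such a form is a homomorphism to the smooth Hermitian dual. The functor $\mathbf V\mapsto e_K\mathbf V$ is an equivalence for small $K$, and it commutes with Hermitian duals.

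So for $V$ of finite length, restriction identifies invariant Hermitian forms on $\mathbf V$ with those on $V$, and also with those on $EV$. These identifications preserve nondegeneracy. The subspaces $V$ and $EV$ are always orthogonal.

Call a representation of either group *bi-unitary* if its $\mathcal L$-module has a positive definite invariant form. We shall prove that every irreducible unitary representation of either group is bi-unitary. This implies (d).

**Lemma 7.** *Let $\tau$ be an irreducible unitary representation of $\mathrm{GL}_d$, and let $V$ be irreducible.*

1. *If $V$ is bi-unitary, so is $\tau\rtimes V$.*
2. *If $V$ is tempered and some irreducible summand of $\tau\rtimes V$ is bi-unitary, then $V$ is bi-unitary.*

*Proof.* We may take $V$ in the metaplectic tower. Let $h\oplus h'$ be an invariant form on $V\oplus EV$, and let $h_\tau$ be the inner product of $\tau$. We claim that the sum of the induced forms on $(\tau\rtimes V)\oplus(\tau\rtimes EV)$ is invariant under the algebra $\mathcal L^{\mathrm{big}}$ of the larger groups.

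Form $\mathcal L_M$ from $\Gamma\boxtimes\mathbf\Pi$ and $\mathcal H_M$, in the way $\mathcal L$ was formed from $\mathbf\Pi$ and $\mathcal H$. As a $*$-algebra it is the tensor product of $\mathcal L$ with a block of the Hecke algebra of $\mathrm{GL}_d$. So $h_\tau\otimes(h\oplus h')$ is $\mathcal L_M$-invariant.

An element $f\in\mathcal L^{\mathrm{big}}$ preserves the orthogonal summand $(\Gamma\rtimes\Pi)\oplus(\Gamma\rtimes\Pi')$ and is $\mathcal H_M$-linear on it. By (10), it acts on $(\tau\rtimes V)\oplus(\tau\rtimes EV)$ as $1\otimes f$. For each of the two larger groups, Mackey's formula gives
$$(\mathrm{Ind}_PZ)^K=\bigoplus_g Z^{K_g},$$
where $g$ runs over the $(P,K)$-double cosets and the $K_g$ are compact open subgroups of the Levi subgroup. This decomposition is functorial in $Z$. It expresses an induced form as an orthogonal sum with positive weights independent of $Z$. After rescaling by the square roots of these weights, $f$ is a matrix with entries in $\mathcal L_M$, and $f^*$ is its conjugate transpose. This proves the claim, and (1) follows.

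In (2), both $V$ and $EV$ are tempered, hence unitary. Take $h>0$. Then $h'$ is definite. If it were negative, every irreducible summand $Z$ of $\tau\rtimes V$ would have an invariant form on $\mathbf Z$ that is positive on $Z$ and negative on $EZ$. By Schur's lemma, no such $Z$ would be bi-unitary. ∎

### 6.2 Deformation of forms

Let $h$ be an invariant Hermitian form on an $\mathcal L$-module $\mathbf V$ of finite length. For a self-adjoint idempotent $e\in\mathcal L$, the space $e\mathbf V$ is finite-dimensional. Let $\mathrm{sig}_h(e)$ be the number of positive squares of $h$ on this space minus the number of negative squares.

If $h$ is nondegenerate, the function $\mathrm{sig}_h$ is a sum of signature functions of nondegenerate forms on some irreducible subquotients of $\mathbf V$. Indeed, an irreducible submodule $S$ is either nondegenerate or isotropic. In the first case it splits off, and in the second we pass to $S^\perp/S$. We call this *Witt reduction*.

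In the orthogonal tower, consider a family
$$I_t=\tau_1|\cdot|^{tz_1}\times\dots\times\tau_r|\cdot|^{tz_r}\rtimes\sigma,\qquad0\le t\le1. \tag{13}$$
Here $z_1>\dots>z_r>0$, the $\tau_i$ and $\sigma$ are irreducible and tempered, and the $\tau_i$ are self-dual. By the Langlands classification, the Langlands quotient $V_t$ of $I_t$ is Hermitian for $t>0$. Every non-tempered irreducible Hermitian representation is $V_1$ for some such family.

**Lemma 8.** *There are nonzero invariant Hermitian forms $h_t$ on the modules $\mathbf I_t$ with the following property. For each $u\in[0,1]$ there is a finite chain of submodules*
$$\mathbf I_u=F^0\supset F^1=\mathrm{rad}\,h_u\supset F^2\supset\cdots,$$
*with nondegenerate invariant Hermitian forms $h_u^i$ on $F^i/F^{i+1}$, where $h_u^0$ is induced by $h_u$, such that*
$$\mathrm{sig}_{h_t}=\sum_i\mathrm{sgn}(t-u)^i\,\mathrm{sig}_{h_u^i}\qquad\text{for all $t\neq u$ near $u$}. \tag{14}$$
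*If $u>0$, then $F^0/F^1=\mathbf V_u$.*

*Proof.* Let $\mathcal O$ be the principal ideal domain of complex-valued real-analytic functions on $[0,1]$. The $\mathbf I_t$ are the fibres of an $\mathcal L\otimes\mathcal O$-module $\mathbf I$. Each $e\mathbf I$ is free of finite rank over $\mathcal O$.

Fix a small $K'$. Invariant $\mathcal O$-valued sesquilinear forms on $\mathbf I$ correspond to those on $e_{K'}\mathbf I$. The latter are the solutions of a linear system over $\mathcal O$ in finitely many unknowns. This system has a nonzero solution at every $t>0$. So its maximal minors vanish identically, and it has a nonzero solution over $\mathcal O$. Taking the Hermitian part of this solution or of $\sqrt{-1}$ times it, we obtain a nonzero Hermitian solution. After dividing by factors $t-u$, we obtain a form $h$ that is nonzero in every fibre.

Divide $\mathbf I$ by the radical of $h$. The resulting form is nondegenerate outside a finite set of fibres, since nondegeneracy can be tested after applying $e_{K'}$. Now take the Jantzen filtration at $u$. Its $i$th term is the image of the set of $v$ for which $h(v,\cdot)$ is divisible by $(t-u)^i$, and $h^i_u$ is induced by $(t-u)^{-i}h$. This construction is $\mathcal L$-invariant and commutes with every self-adjoint idempotent $e$. Formula (14) is the usual formula for an analytic family of Hermitian matrices [Vo, Proposition 3.3], applied to each $e\mathbf I$.

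Let $u>0$. Then $h_u$ gives a nonzero map from $I_u$ to its Hermitian dual. Its image has $V_u$ as its unique irreducible quotient and as its unique irreducible submodule. Since $V_u$ occurs once in $I_u$, the image is $V_u$. ∎

### 6.3 Tempered representations

**Proposition 9.** *Every irreducible tempered representation is bi-unitary.*

*Proof.* We work in the orthogonal tower and induct on the rank. For a supercuspidal block, $\mathcal A=\mathcal H=\mathbb C$, and the form on $\mathbf\Pi$ is itself positive definite. A tempered representation that is not square-integrable is covered by induction and Lemma 7(1).

Let $\sigma$ be square-integrable and not supercuspidal. By Proposition 2 there is $D=D_{\rho,x}$, with $a=2x+1\ge2$ and $\rho\boxtimes S_a$ symplectic, such that $\sigma^-=D\sigma$ is irreducible and tempered and $D\sigma^-=0$. Then $\sigma\hookrightarrow\rho|\cdot|^x\rtimes\sigma^-$. By induction $\sigma^-$ is bi-unitary. We shall connect $\sigma$ to $\sigma^-$ through a complementary series of a possibly larger group. Put
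$$I_t=\delta_{a-1}|\cdot|^{t/2}\rtimes\sigma^-,\qquad\text{so that}\quad I_1=\delta[1-x,x]\rtimes\sigma^-.$$

*The representation $I_t$ is irreducible for $0\le t<1$.* For $t=0$ this follows from (L2), since $\rho\boxtimes S_{a-1}$ is orthogonal. Let $0<t<1$. Embed $\delta_{a-1}|\cdot|^{t/2}$ and $\sigma^-$ in representations induced from supercuspidals, with real exponents $y_i$ and $x_j$ respectively. Then $y_i\in\frac{t+a}2+\mathbb Z$, and $x_j\in\frac12\mathbb Z$ by Corollary 3.

The long intertwining operator of $I_t$ is the restriction of a composite of rank-one operators. Those of general linear type have real parameters $y_i\pm x_j$ or $y_i+y_j$, which are not integers. The others have parameters $y_i\notin\frac12\mathbb Z$. By (R), Corollary 3 and the rank-one theory for general linear groups, all these operators are regular and bijective. So the long operator is injective. Its image is the Langlands quotient, and hence $I_t$ is irreducible.

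*Every irreducible subquotient of $I_1$ is bi-unitary.* By Lemma 7(1), $I_0$ is bi-unitary. So in Lemma 8 we may take $h_0>0$. By irreducibility and (14), $h_t>0$ for all $t<1$. At $u=1$, formula (14) gives
$$\dim e\mathbf I_1=\sum_i(-1)^i\,\mathrm{sig}_{h_1^i}(e)$$
for every self-adjoint idempotent $e$. Hence the quotients $F^i/F^{i+1}$ exhaust $\mathbf I_1$, and every $(-1)^ih^i_1$ is positive definite.

*The representations $I_1$ and $\delta_{a-2}\rtimes\sigma$ have a common constituent.* In the Grothendieck group, both are bounded above by
$$Z=\rho|\cdot|^x\times\delta_{a-2}\rtimes\sigma^-.$$
By (1),
$$DZ=DI_1=D(\delta_{a-2}\rtimes\sigma)=\delta_{a-2}\rtimes\sigma^-\ne0.$$
So any constituent of $Z$ that is not killed by $D$ occurs in both.

Thus $\delta_{a-2}\rtimes\sigma$ has a bi-unitary irreducible summand. By Lemma 7(2), $\sigma$ is bi-unitary. ∎

**Proposition 10.** *Let $h$ be a nondegenerate invariant Hermitian form on an irreducible $\mathcal L$-module. There are finitely many irreducible tempered $Z_j$ in the block, and integers $n_j$, such that*
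$$\mathrm{sig}_h(e)=\sum_jn_j\dim e\mathbf Z_j \tag{15}$$
*for every self-adjoint idempotent $e\in\mathcal L$.*

*Proof.* Let $\mathcal W$ be the group of functions of $e$ that have the form of the right side of (15). By Proposition 9, it contains the signature function of every invariant Hermitian form on an irreducible tempered module.

Work in the orthogonal tower. Suppose a supercuspidal support has general linear factors $\rho_j|\cdot|^{x_j}$, with $\rho_j$ unitary on $\mathrm{GL}_{d_j}$ and $x_j$ real. Call $\sum d_jx_j^2$ its *size*. For an irreducible $V$, let $\beta(V)$ be the size of the support of its tempered Langlands datum, and let $z(V)$ be its Langlands exponent. The support of $V$ has size $\beta(V)+\|z(V)\|^2$.

Every other constituent of the standard module of $V$ has the same support and a Langlands exponent of strictly smaller norm [BW, XI.2.13]. It therefore has strictly larger $\beta$. Moreover, $\beta$ takes finitely many values on a block, by Harish-Chandra's finiteness theorem for square-integrable representations [Wa, VIII.1]. We use descending induction on $\beta$.

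Let $V=V_1$ be non-tempered and Hermitian, and take its family (13). The number $\beta(V_u)$ is independent of $u>0$. By induction and Witt reduction, $\mathrm{sig}_{h_u^i}\in\mathcal W$ for $u>0$ and $i\ge1$. So by (14), the class of $\mathrm{sig}_{h_t}$ modulo $\mathcal W$ is locally constant on $(0,1]$, and hence constant.

All constituents of $I_0$ are tempered. Formula (14) at $u=0$ therefore shows that this class is zero. Since $h$ is a real multiple of $h_1^0$, the proposition follows. ∎

### 6.4 From compact subgroups to projective modules

The next lemma is a form of the abstract Selberg principle of Blanc and Brylinski [BB]. We include a proof that covers the metaplectic group. It uses two standard theorems, both proved for covering groups in [Li1]. First, characters are locally integrable functions. Second, a test function whose trace vanishes in every irreducible representation has vanishing regular semisimple orbital integrals [Ka].

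**Lemma 11.** *Let $G$ be a group in either tower, and let $\Theta=\sum n_jZ_j$ be a virtual representation. Suppose that every irreducible representation of every compact open subgroup has multiplicity zero in $\Theta$. Then*
$$\sum_j n_j\dim\mathrm{Hom}_G(Q,Z_j)=0$$
*for every finitely generated projective representation $Q$.*

*Proof.* Represent $Q$ by an idempotent matrix over the Hecke algebra of $G$, and let $f$ be the sum of its diagonal entries. Then $\mathrm{tr}\,Z(f)=\dim\mathrm{Hom}_G(Q,Z)$ for every admissible $Z$. We must show that $\Theta(f)=0$.

By hypothesis, the character of $\Theta$ vanishes almost everywhere on each compact open subgroup. Every compact element lies in such a subgroup. By Weyl's integration formula, it suffices to show that the orbital integral of $f$ vanishes at each non-compact regular semisimple element $\gamma$.

The eigenspaces of $\gamma$ for eigenvalues of absolute value less than $1$ span a nonzero isotropic subspace defined over $F$. So $\gamma$ is conjugate to an element $(g,\gamma_0)$ of a maximal Levi subgroup $M=\mathrm{GL}_d\times G_0$, with $\mathrm{val}\det g\ne0$. Let $f_M$ be the constant term of $f$. Let $f_{M,l}$ be its restriction to the set where $\mathrm{val}\det=l$. For every irreducible representation $\tau\boxtimes\pi$ of $M$,
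$$\mathrm{tr}\,(\tau|\cdot|^z\rtimes\pi)(f)=\sum_lq^{-lz}\,\mathrm{tr}\,(\tau\boxtimes\pi)(f_{M,l}).$$
The left side is an integer for every $z\in\mathbb C$, so it is constant. Hence for $l\ne0$ all traces of $f_{M,l}$ vanish, and so do its regular semisimple orbital integrals. By parabolic descent, the orbital integral of $f$ at $\gamma$ is zero. ∎

### 6.5 Proof of (d)

Let $V$ be an irreducible unitary representation of the metaplectic group $G$. Extend its inner product to an invariant form $h$ on $\mathbf V$, and write $\mathrm{sig}_h$ as in (15), with the $Z_j$ representations of $G$.

Let $e\in\mathcal L$ be the isotypic projector for an irreducible representation of a compact open subgroup of $G$. It is self-adjoint and $e\mathbf V\subset V$. So $\mathrm{sig}_h(e)=\dim eV$. By (15), the virtual representation $V-\sum n_jZ_j$ satisfies the hypothesis of Lemma 11.

Let $K'$ be any compact open subgroup of $G'$. Apply Lemma 11 to the finitely generated projective representation $E^{-1}(Q_{K'})$. Together with (15), this gives
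$$\dim(EV)^{K'}=\sum_jn_j\dim(EZ_j)^{K'}=\mathrm{sig}_h(e_{K'}).$$
So $h$ is positive definite on $(EV)^{K'}$. Since $K'$ is arbitrary, $EV$ is unitary.

Exchanging the roles of $G$ and $G'$ gives the converse. This completes the proof of the Theorem. ∎

## References

[AM] H. Atobe, A. Mínguez, *Unitary dual of p-adic split SO(2n+1) and Sp(2n): the good parity case (and slightly beyond)*, preprint, 2025.

[Ar] J. Arthur, *The Endoscopic Classification of Representations*, AMS Colloq. Publ. 61, 2013.

[At] H. Atobe, *Jacquet modules and local Langlands correspondence*, Invent. Math. 219 (2020).

[BB] P. Blanc, J.-L. Brylinski, *Cyclic homology and the Selberg principle*, J. Funct. Anal. 109 (1992).

[BC] D. Barbasch, D. Ciubotaru, *Unitary equivalences for reductive p-adic groups*, Amer. J. Math. 135 (2013).

[BJ] D. Ban, C. Jantzen, *The Langlands quotient theorem for finite central extensions of p-adic groups*, Glas. Mat. 48 (2013).

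[BM] D. Barbasch, A. Moy, *A unitarity criterion for p-adic groups*, Invent. Math. 98 (1989).

[BW] A. Borel, N. Wallach, *Continuous Cohomology, Discrete Subgroups, and Representations of Reductive Groups*, 2nd ed., AMS, 2000.

[Ca] W. Casselman, *A new non-unitarity argument for p-adic representations*, J. Fac. Sci. Univ. Tokyo 28 (1981).

[ChF] F. Chen, *Commutation of transfer and Aubert–Zelevinski involution for metaplectic groups*, arXiv:2410.02481.

[ChJ] J. Chen, *Construction of local Arthur packets for metaplectic groups and the Adams conjecture*, arXiv:2603.11602.

[CL] F. Chen, W.-W. Li, *Spectral transfer for metaplectic groups. II. Hecke algebra correspondences*, arXiv:2502.00781.

[GR] B. Gross, M. Reeder, *Arithmetic invariants of discrete Langlands parameters*, Duke Math. J. 154 (2010).

[GS1] W. T. Gan, G. Savin, *Representations of metaplectic groups I*, Compos. Math. 148 (2012).

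[GS2] W. T. Gan, G. Savin, *Representations of metaplectic groups II*, Represent. Theory 16 (2012).

[He] V. Heiermann, *Opérateurs d'entrelacement et algèbres de Hecke avec paramètres d'un groupe réductif p-adique: le cas des groupes classiques*, Selecta Math. 17 (2011).

[Hi] K. Hiraga, *On functoriality of Zelevinski involutions*, Compos. Math. 140 (2004).

[HM] M. Hanzer, G. Muić, *Parabolic induction and Jacquet functors for metaplectic groups*, J. Algebra 323 (2010).

[HW] V. Heiermann, C. Wu, *Intertwining algebras and affine Hecke algebras for finite central extensions of classical p-adic groups with application to metaplectic groups*, arXiv:2508.04303.

[Is] H. Ishimoto, *The endoscopic classification of representations of non-quasi-split odd special orthogonal groups for generic parameters*, Int. Math. Res. Not. (2024).

[Ka] D. Kazhdan, *Cuspidal geometry of p-adic groups*, J. Analyse Math. 47 (1986).

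[Li1] W.-W. Li, *La formule des traces pour les revêtements de groupes réductifs connexes. II. Analyse harmonique locale*, Ann. Sci. Éc. Norm. Supér. 45 (2012).

[Li2] W.-W. Li, *Spectral transfer for metaplectic groups. I. Local character relations*, J. Inst. Math. Jussieu 18 (2019).

[Li3] W.-W. Li, *Arthur packets for metaplectic groups*, arXiv:2410.13606.

[Lo] C.-H. Lo, *On unitary representations of p-adic Sp(2n) and SO(2n+1) of purely bad parity*, arXiv:2610.41742.

[Lu] C. Luo, *Endoscopic character identities for metaplectic groups*, J. Reine Angew. Math. 768 (2020).

[Mo] C. Mœglin, *Paquets stables des séries discrètes accessibles par endoscopie tordue; leur paramètre de Langlands*, Contemp. Math. 614 (2014).

[Si] A. Silberger, *Special representations of reductive p-adic groups are not integrable*, Ann. of Math. 111 (1980).

[Ta] M. Tadić, *Structure arising from induction and Jacquet modules of representations of classical p-adic groups*, J. Algebra 177 (1995).

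[TW] S. Takeda, A. Wood, *Hecke algebra correspondences for the metaplectic group*, Trans. Amer. Math. Soc. 370 (2018).

[Vo] D. Vogan, *Unitarizability of certain series of representations*, Ann. of Math. 120 (1984).

[Wa] J.-L. Waldspurger, *La formule de Plancherel pour les groupes p-adiques*, J. Inst. Math. Jussieu 2 (2003).

[Xu] B. Xu, *On the cuspidal support of discrete series for p-adic quasisplit Sp(N) and SO(N)*, Manuscripta Math. 154 (2017).
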